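\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\R}{\mathbb R}
\newcommand{\step}[1]{\vspace{2mm}\noindent{\bf Step #1.}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf Energy cascades in partially solvable\vspace{2mm}\\
resonant systems and two quintic PDEs}
\vskip 10mm
{\bf ABSTRACT}
\end{center}

Biasi, Bizo\'n and Evnin identified a class of resonant systems with an extra conservation law. It contains the weakly nonlinear limits of the quintic Schr\"odinger equation in a one-dimensional harmonic trap and of the conformally invariant quintic wave equation on the two-sphere. We prove that, for every $s>1$, both PDEs have smooth solutions whose $H^s$ norm starts arbitrarily small and becomes arbitrarily large. For the resonant system of the Schr\"odinger equation, which is also the quintic continuous resonant equation, we obtain an infinite cascade and its sharp exponent. Every solution is $O(t^{(s-1)/3})$ in $H^s(\R)$, generic solutions attain this exponent, and an explicit smooth initial state has $H^s$ norm $t^{(s-1)/3+o(1)}$ for all $s>1$. Arbitrarily large growth of high norms also holds throughout the class at finite values of its parameter, under mild conditions on the couplings.

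\section{Introduction}

Waves confined by a harmonic trap or a round sphere can have equidistant normal frequencies. At small amplitude, the slow exchange of energy among their modes is then governed by a resonant system
\beq
i\,\frac{d\alpha_n}{dt}=\NN(\alpha)_n\equiv\hspace{-3mm}\sum_{n+n_2+\dots+n_k=m_1+\dots+m_k}\hspace{-3mm}C_{nn_2\dots n_km_1\dots m_k}\,\bar\alpha_{n_2}\cdots\bar\alpha_{n_k}\alpha_{m_1}\cdots\alpha_{m_k}.
\label{res}
\eeq
The indices are nonnegative integers, and $k=2$ and $k=3$ give cubic and quintic systems. The real couplings $C$ are symmetric within each group of $k$ indices and under exchange of the groups. Two quintic examples come from the trapped Schr\"odinger equation
\beq
i\,\del_t\Psi=\tfrac12(-\del_x^2+x^2)\Psi+|\Psi|^4\Psi,\qquad x\in\R,
\label{NLS}
\eeq
and from axisymmetric real solutions of the conformally invariant wave equation on $S^2$,
\beq
\del_t^2\phi-\Delta_{S^2}\phi+\tfrac14\phi+\phi^5=0.
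\label{NLW}
\eeq
Biasi, Bizo\'n and Evnin \cite{BBE} showed that both belong to a partially solvable class, first constructed for cubic systems in \cite{AO}, whose members have an extra conserved quantity and many explicit stationary states.

The explicit solutions of \cite{AO,BBE} have constant or periodic spectra. The question behind much of the subject, however, is whether energy can move to arbitrarily short scales. It arises in the instability of Anti-de Sitter spacetime \cite{BR} and in Bourgain's problem on the growth of Sobolev norms \cite{Bourgain}. For the cubic Schr\"odinger equation on the two-torus, growth from arbitrarily small to arbitrarily large norms was proved in \cite{CKSTT}, and unbounded solutions are constructed in the recent preprint \cite{Chen}. Among systems of the form (\ref{res}), cascades are known for the integrable Szeg\H o equation \cite{GG} and for systems designed to have suitable invariant manifolds, see \cite{BCEI} and the references there. In harmonic traps they have been produced by time-dependent potentials \cite{FR} and in coupled Landau level equations \cite{ST}. Weak turbulence on black hole backgrounds is treated in \cite{KM}. We know of no such result for (\ref{NLS}), (\ref{NLW}) or their resonant systems.

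Our purpose is to establish this transfer of energy. For both PDEs, we prove growth in the sense of \cite{CKSTT} for every $s>1$, which is the entire range above the conserved energy. For the resonant system of (\ref{NLS}), we follow single solutions for all time. This system is also the large-box limit of the quintic Schr\"odinger equation without a trap \cite{fennell,BGHS}, the one-dimensional analog of the continuous resonant equation of \cite{FGH}. In that setting the cascade is measured by the ordinary norms $H^s(\R)$. We show that their maximal growth exponent is $(s-1)/3$, and that every smooth initial state of finite variance with an algebraic tail cascades. For example,
\beq
u(0,x)=\frac{(1+x^2)^{-3/4}}{\ln(2+x^2)}\qquad\Longrightarrow\qquad \lim_{t\to\infty}\frac{\ln\|u(t)\|_{H^s}}{\ln t}=\frac{s-1}3\quad\mbox{for all }s>1.
\label{example}
\eeq
For the PDEs themselves, our initial data depend on the desired growth, and we do not obtain a single unbounded solution.

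One mechanism underlies all these results. A faint wave far from the bulk of the solution in phase space feels the bulk as a weak potential. This slowly turns it from a direction that the norm hardly sees into one that the norm weighs heavily. A linear relative of this effect is the displacement of singularities by perturbations of the harmonic oscillator, see \cite{DGW} and the references there. The work lies in controlling the nonlinear interactions during the long time that the turn takes.

Section 2 presents the idea in its simplest form, which applies to general systems in the class at high regularity. Section 3 treats the resonant system of (\ref{NLS}), and section 4 that of (\ref{NLW}). In section 5 we pass to the PDEs. Further examples are collected in the appendix.


\section{Boosts and norm growth in partially solvable systems}\label{sec:gen}

\subsection{The symmetry behind the extra conservation law}

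We write $\|\alpha\|_\sigma^2=\sum(1+n)^\sigma|\alpha_n|^2$ and $\|\cdot\|=\|\cdot\|_0$, and call $\alpha$ smooth if all these norms are finite. The basis vectors are $e_n$, with $\hat ne_n=ne_n$. Inner products are antilinear in the first entry. Let $\HH(u_1,\dots,u_{2k})$ be the form with coefficients $C$ on resonant sets of indices, antilinear in its first $k$ arguments, so that $\langle f,\NN(u)\rangle=\HH(f,u,\dots,u)$. We call the two groups of arguments its \emph{sides}. For an operator $A$, solutions of (\ref{res}) satisfy
\beq
\frac d{dt}\langle u,Au\rangle=\frac ik\,\FF_A(u,\dots,u),\qquad
\FF_A=\sum_{j>k}\HH(\dots,Au_j,\dots)-\sum_{j\le k}\HH(\dots,A^*u_j,\dots).
\label{flux}
\eeq
Since $\FF_1=\FF_{\hat n}=0$, the mass $\|u\|^2$ and the energy $\langle u,\hat nu\rangle$ are conserved.

Given $0<G<\infty$, set $c_n=\sqrt{(n+1)(n+G)}$ and
\[
L_+e_n=c_ne_{n+1},\qquad L_-=L_+^*,\qquad L_0=\hat n+G/2,\qquad X=(L_++L_-)/2.
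\]
The finite difference identity defining the class of \cite{AO,BBE} says precisely that $\FF_{L_+}=0$, so that $Z=\langle u,L_+u\rangle$ is conserved. We take this as the definition for all $k\ge2$. The relations $[L_0,L_\pm]=\pm L_\pm$ and $[L_-,L_+]=2L_0$ are those of $\mathfrak{su}(1,1)$; the origin of this symmetry in breathing modes is explained in \cite{Evnin}.

Consider the unitary boosts $B_\Lambda=\exp[\frac12(L_--L_+)\ln\Lambda]$. On the functions $F(z)=\sum f_n\alpha_nz^n$, with $f_n=\sqrt{(G)_n/n!}$, one has $L_-=\del_z$ and $L_+=z^2\del_z+Gz$. Therefore
\beq
(B_\Lambda F)(z)=\frac{(1-q^2)^{G/2}}{(1+qz)^G}\,F\Big(\frac{z+q}{1+qz}\Big),\qquad q=\frac{\Lambda-1}{\Lambda+1}.
\label{moebius}
\eeq
Boosts thus preserve smoothness. They preserve $\HH$ because $\FF_{L_\pm}=0$, so they map solutions to solutions. The commutation relations give
\beq
L_\Lambda\equiv B_\Lambda^*L_0B_\Lambda=\Lambda^{-1}L_0+\tfrac12(\Lambda-\Lambda^{-1})(L_0-X).
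\label{LL}
\eeq
Positivity for all $\Lambda$ shows that $\pm X\le L_0$, so $0\le L_\Lambda\le\Lambda L_0$ for $\Lambda\ge1$. The norm $\|B_\Lambda u\|_\sigma$ is comparable to $\|L_\Lambda^{\sigma/2}u\|$.

Fix $0\le\varphi\in C_c^\infty(-1,1)$ equal to 1 near 0. For large integers $\ell$, let $w^\ell$ be the unit vector with entries proportional to $\varphi((n-\ell)/\sqrt\ell)$. We have
\[
((L_0-X)w)_n=\tfrac12c_{n-1}(w_n-w_{n-1})-\tfrac12c_n(w_{n+1}-w_n)+d_nw_n,
\]
where $d_n=n+(G-c_n-c_{n-1})/2=O(1/n)$. Each difference gains a factor $\ell^{-1/2}$ on $w^\ell$. Hence both $L_0-X$ and $L_0/\ell$ preserve the class of families $\ell^{-1/4}\varphi_\ell((n-\ell)/\sqrt\ell)$ with $\varphi_\ell$ bounded in $C_c^\infty$. Taking powers of (\ref{LL}) and interpolating, we obtain
\beq
\|B_\Lambda e_0\|_\sigma+\|B_\Lambda w^\ell\|_\sigma\le C_\sigma\Lambda^{\sigma/2}\qquad\mbox{for }\Lambda\ge\sqrt\ell,\quad\sigma\ge0.
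\label{packet}
\eeq
After a boost, a high packet with aligned phases is therefore no larger than mode 0. It becomes much larger once the phases lose their alignment.

\subsection{Growth at high regularity}

Let $\Omega_n=k\,C_{n0\dots0\,n0\dots0}$, which for $n\ge1$ is the frequency of mode $n$ in the field of mode 0.

\begin{theorem}\label{thm:gen}
Suppose that the couplings in (\ref{res}) are bounded and that $\FF_{L_+}=0$ for some $0<G<\infty$. Suppose also that $|\Omega_{n+1}-\Omega_n|\ge n^{-\gamma}$ for some $\gamma>0$ and infinitely many $n$. Then for all $\sigma\ge3(\gamma+1)$ and $\delta>0$, there is a smooth solution on an interval $[0,T]$ with $\|\alpha(0)\|_\sigma\le\delta$ and $\|\alpha(T)\|_\sigma\ge1/\delta$.
\end{theorem}

To prove this, let $\ell$ be a large index of the stated kind. Put $T=\pi/|\Omega_{\ell+1}-\Omega_\ell|$ and $u(0)=e_0+aw^\ell$ with $a=\ell^{-\gamma-1}$. By Young's inequality, the solution exists and stays smooth while its $\ell^1$ norm is finite. Write $u=u_0e_0+v$ with $v_0=0$. Mass conservation gives $|u_0|^2=1+a^2-\|v\|^2$. The resonance condition then gives
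\[
i\dot v=\Omega v+O(\|v\|_{\ell^1}^2+a^2\|v\|_{\ell^1})\qquad\mbox{in }\ell^1.
\]
Since $\|v(0)\|_{\ell^1}\lesssim a\ell^{1/4}$ and $Ta\ell^{1/4}\to0$, a continuity argument yields
\[
\|v(T)-ae^{-iT\Omega}w^\ell\|_{\ell^1}\lesssim Ta^2\ell^{1/2}\lesssim a\ell^{-1/2}.
\]
Thus at time $T$ we have $|v_\ell|\gtrsim a\ell^{-1/4}$, $v_{\ell+1}/v_\ell=-1+o(1)$ and $|v_{\ell-1}/v_\ell|=1+o(1)$. By (\ref{LL}), $|(L_\Lambda v)_\ell|\gtrsim a\Lambda\ell^{3/4}$. As $\|v\|\le2a$ and $\sigma\ge2$, H\"older's inequality gives
\[
\|L_\Lambda^{\sigma/2}v(T)\|\gtrsim a\,(\Lambda\ell^{3/4})^{\sigma/2}\ge\Lambda^{\sigma/2}\ell^{(\gamma+1)/8}.
\]
Take $\Lambda=\sqrt\ell$. By (\ref{packet}), the norm of the solution $B_\Lambda u$ grows by a factor that tends to infinity with $\ell$. The scaling $\alpha(t)\mapsto\eps\alpha(\eps^{2k-2}t)$ makes the initial norm equal to $\delta$, which completes the proof.


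\section{An infinite cascade in the Schr\"odinger resonant system}\label{sec:nls}

We represent the resonant system of (\ref{NLS}) by $u(x)=\sum\alpha_n\psi_n(x)$, where $\psi_n$ are the normalized Hermite functions. We use the following results of Fennell \cite{fennell}. After a rescaling of time,
\beq
\HH(u_1,\dots,u_6)=\int\overline{u_1(x_1)u_2(x_2)u_3(x_3)}\,u_4(y_1)u_5(y_2)u_6(y_3)\,d\Gamma,\qquad d\Gamma=d^3x\,\frac{d\vartheta}{2\pi},
\label{rot}
\eeq
where $y$ is the rotation of $x\in\R^3$ by the angle $\vartheta$ about $(1,1,1)$. (For the Strichartz norm, this formula goes back to \cite{HZ}.) The flow is globally well posed in $H^s$ for $s\ge0$. It commutes with the Fourier transform and with unitary dilations, and it conserves $\|u\|$, $\|xu\|$ and $\|u'\|$ when they are finite.

\begin{theorem}\label{thm:cascade}
Let $s>1$ and $u(0)\in H^s(\R)$.
\begin{itemize}
\item[(a)] One has $\|u(t)\|_{H^s}\le C(1+|t|)^{(s-1)/3}$.
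\item[(b)] Suppose that $xu(0)\in L^2$ and that $\beta=\sup\{b:|x|^bu(0)\in L^2\}$ is less than $s$. Then
\beq
\limsup_{t\to\infty}\frac{\ln\|u(t)\|_{H^s}}{\ln t}\ge\frac{s-\beta}3.
\label{lower}
\eeq
If $\int_{|x|\ge R}|u(0)|^2dx=R^{-2\beta+o(1)}$ as $R\to\infty$, the same holds with $\liminf$.
\item[(c)] The left side of (\ref{lower}) equals $(s-1)/3$ on a dense $G_\delta$ set of data in $H^s(\R)$.
\end{itemize}
\end{theorem}

\noindent No smallness is assumed. The example (\ref{example}) follows from (a) and (b) with $\beta=1$.

\subsection{The flux of mass and the upper bound}

Up to a constant, $d\Gamma=\delta(\Sigma_1)\delta(\Sigma_2)\,d^3x\,d^3y$, where $\Sigma_j=\sum x_i^j-\sum y_i^j$. Hence (\ref{rot}) is a positive multiple of the integral over $(\tau,z)\in\R^2$ of $\overline{E_{u_1}E_{u_2}E_{u_3}}E_{u_4}E_{u_5}E_{u_6}$, where
\[
E_f(\tau,z)=\int e^{i(zx-\tau x^2)}f(x)\,dx.
\]
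Let $\xi_1,\dots,\xi_6$ be the six variables in any order, and let $F=\prod f_j(\xi_j)$ with $f_j\ge0$. Then
\begin{align}
\int F\,d\Gamma&\le\prod_{j\le6}\|f_j\|,\label{E0}\\
\int|\xi_1-\xi_2|^{1/2}F\,d\Gamma&\lesssim\|f_6\|_{L^1}\prod_{j\le5}\|f_j\|,\label{E1}\\
\int|\xi_1-\xi_2|^{1/2}|\xi_3-\xi_4|^{1/2}F\,d\Gamma&\lesssim\|f_5\|_{L^1}\|f_6\|_{L^1}\prod_{j\le4}\|f_j\|.\label{E2}
\end{align}
The first bound is the Cauchy--Schwarz inequality, and it implies $\|E_f\|_{L^6}\lesssim\|f\|$. The maps $(\xi_1,\xi_2)\mapsto(\xi_1\pm\xi_2,\xi_1^2\pm\xi_2^2)$ have Jacobian $2|\xi_1-\xi_2|$ and are at most two-to-one off the diagonal. By Plancherel's theorem, each weighted pair therefore gives a factor bounded in $L^2(d\tau\,dz)$. This is the bilinear estimate of \cite{OT}. Together with $\|E_f\|_{L^\infty}\le\|f\|_{L^1}$ and H\"older's inequality, it proves (\ref{E1}) and (\ref{E2}).

On the resonant set $\Sigma_1=\Sigma_2=0$, the cubics $\prod(\zeta-x_i)$ and $\prod(\zeta-y_i)$ differ by a constant of modulus
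\[
\Delta=|x_1x_2x_3-y_1y_2y_3|.
\]
Deform one into the other by varying the constant term. The roots $\zeta_i$ stay real and move monotonically. Up to sign, the derivative of $\sum b(\zeta_i)$ is $\sum_ib'(\zeta_i)/\prod_{j\ne i}(\zeta_i-\zeta_j)$, a second divided difference of $b'$. Thus
\beq
\Big|\sum b(x_i)-\sum b(y_i)\Big|\le\tfrac12\Delta\sup|b'''|,
\label{third}
\eeq
with the supremum taken over the smallest interval containing the six variables.

We claim that for any two of the six arguments, labelled $p$ and $q$,
\beq
\int\Delta\,F\,d\Gamma\lesssim\|f_p\|\,\|f_q\|\prod_{j\ne p,q}\|(1+|x|)f_j\|.
\label{key}
\eeq
Order the variables by decreasing modulus and put $N_j=1+|\xi_j|$. Since $|x|=|y|$, the largest variable on each side is at least $|\xi_1|/\sqrt3$ in modulus. The second and third variables on either side are then $O(N_3)$ and $O(N_4)$, so $\Delta\lesssim N_1N_3N_4$. We show that one of the following holds:
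\begin{itemize}
\item[(i)] $\Delta\lesssim N_3N_4N_5$;
\item[(ii)] $\xi_1,\dots,\xi_4$ split into two pairs, each separated by a distance $\gtrsim N_1$.
\end{itemize}
Fix a small absolute constant $\varkappa$. If $N_5\ge\varkappa N_1$, then (i) holds. If $N_3\le N_1/10$, then (ii) holds with the pairs $(\xi_1,\xi_3)$ and $(\xi_2,\xi_4)$. Assume that neither occurs.

If $\xi_5$ and $\xi_6$ lie on opposite sides, evaluate the cubic of the side containing $\xi_4$ at the small variable of the other side. This gives $\Delta\lesssim N_1N_4N_5$, hence (i). If they lie on the same side, say they are $y_2$ and $y_3$. Then $|y_1|\sim N_1$, and after division by $y_1$ both $\sum x_i$ and $\sum x_i^2$ equal $1+O(\varkappa)$. The $x_i^2$ cannot all be close to $1/3$, since $(\sum x_i)^2$ would then be close to $3$ or $1/3$. So, after relabelling, $|x_1^2-x_2^2|\gtrsim1$. Both $|x_1-x_2|$ and $|y_1-x_3|=|x_1+x_2|+O(\varkappa)$ are then bounded below, which is (ii).

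The four weights in (\ref{key}) have product at least $N_3N_4N_5N_6$. In case (i), (\ref{key}) thus follows from (\ref{E0}). In case (ii) it follows from (\ref{E2}) and $\|f/(1+|x|)\|_{L^1}\lesssim\|f\|$.

Now assume $xu\in L^2$ and define
\[
M(R,t)=\int_{|x|\ge R}|u(t,x)|^2dx\le CR^{-2}.
\]
Let $b$ be a bounded function with bounded third derivative that vanishes on $(-1,1)$. If one variable has modulus at least $R$, each side contains a variable of modulus at least $R/2$. So (\ref{flux}), (\ref{third}) and (\ref{key}) give
\beq
\Big|\frac d{dt}\int b(x/R)|u|^2dx\Big|\le CR^{-3}M(R/2,t),
\label{massflux}
\eeq
and in particular
\beq
M(2R,t)\le M(R,0)+CR^{-3}\int_0^tM(R/2,t')\,dt'.
\label{tail}
\eeq
Iterating (\ref{tail}) about $a/\eps$ times, we find for any $a,\eps>0$ that
\beq
M(R,0)\lesssim R^{-a}\qquad\Longrightarrow\qquad M(R,t)\lesssim R^{-a}\quad\mbox{for }0\le t\le R^{3-\eps}.
\label{persist}
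\eeq

If $u\in H^1$, these statements hold for the tail $\hat M$ of the Fourier transform $\hat u$. Let $I=\sum R^{2s}\hat M(R,t)$, summed over dyadic $R\ge R_0\ge1$. Then (\ref{tail}) and $\hat M\lesssim R^{-2}$ give
\[
I(t)\lesssim\|u(0)\|_{H^s}^2+R_0^{-3}\int_0^t\big(I(t')+R_0^{2s-2}\big)\,dt'.
\]
By Gronwall's inequality, $I\lesssim R_0^{2s-2}$ for $t\le R_0^3$. Frequencies below $R_0$ contribute $O(R_0^{2s-2})$ to $\|u\|_{H^s}^2$ because $\|u\|_{H^1}$ is conserved. Negative times are treated in the same way, and (a) follows.

\subsection{The force on a distant tail}

Assume that $u\ne0$ and $xu,u'\in L^2$. Constants below depend on an upper bound for $\|xu\|+\|u'\|$ and a lower bound for $\|u\|$, so they are uniform in time. Fix $\chi\in C_c^\infty(1,5)$ with $0\le\chi\le1$ and $\chi=1$ on $[2,4]$. For large $R$ and $R^{-1/2}\le\eta\le1/8$, set $b(x)=\chi(x/R)^2$ and
\[
J=\mathrm{Im}\int b\,\bar uu'\,dx,\qquad m=\int b|u|^2dx,\qquad M=M(R/8,t),\qquad\kappa^2=\int_{|x|\ge\eta R}|u'|^2dx.
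\]
Thus $J$ is the momentum and $m$ the mass at distance $R$, and $|J|\le\kappa\sqrt M$. We claim that
\beq
R^2\,\frac{dJ}{dt}\ge c\,m-C\eta M-\frac{C\kappa^2}{\eta R^2}.
\label{force}
\eeq
In words, a slow tail is repelled by the bulk, whatever the bulk does. Step 1 gives an exact formula for $\dot J$, step 2 bounds its gradient terms, and step 3 extracts the positive term.

\step1 Let $F=\overline{u(x_1)u(x_2)u(x_3)}u(y_1)u(y_2)u(y_3)$, and let $V=\sum b(\xi_j)\del_{\xi_j}$ be a vector field on $\R^6$. By (\ref{flux}), $3\dot J=\int(VF+\frac12F\,\mathrm{div}\,V)\,d\Gamma$. Define
\begin{gather*}
x_*=\tfrac13\sum x_i,\qquad r^2=\sum(x_i-x_*)^2,\qquad b_1=\sum b(x_i)-\sum b(y_i),\\
b_2=\sum(x_i-x_*)b(x_i)-\sum(y_i-x_*)b(y_i),\qquad
Y=\sum_i\Big[\frac{b_1}3+\frac{b_2}{r^2}(x_i-x_*)\Big]\del_{x_i}.
\end{gather*}
The field $V-Y$ annihilates $\Sigma_1$ and $\Sigma_2$ identically, so $\int\mathrm{div}(F(V-Y))\,d\Gamma=0$. The set $r=0$ does not contribute: on the resonant set $(V-Y)r=O(r)$, so a cutoff near it can be removed. Subtracting, we obtain
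\beq
3\dot J=\int(YF+KF)\,d\Gamma,
\label{exact}
\eeq
where $K=\mathrm{div}\,Y-\frac12\mathrm{div}\,V$, that is,
\[
K=\frac13\sum b'(x_i)+\frac1{r^2}\sum\big[(x_i-x_*)b(x_i)+(x_i-x_*)^2b'(x_i)\big]-\frac12\sum b'(\xi_j).
\]
On the resonant set, $Y$ is bounded and $|K|\lesssim1/R$. So the integration by parts extends from $C_c^\infty$ to $H^1$ by (\ref{E0}). Both $Y$ and $K$ vanish unless some variable lies in $[R,5R]$, and then each side has a variable of modulus at least $R/2$.

\step2 Applying (\ref{third}) to $b$ and to $(x-x_*)b$ gives $|Y|\lesssim\Delta(R^{-3}+R^{-2}r^{-1})$. If $r<R/10$ and $Y\ne0$, all six variables exceed $R/2$. By (\ref{E0}), this region contributes $O(\kappa M^{5/2})$ to the integral of $YF$.

Elsewhere $|Y|\lesssim R^{-3}\Delta$, and we use (\ref{key}). If the differentiated variable has modulus at least $\eta R$, we leave it unweighted, together with a large variable from the other side. Otherwise we leave two large variables unweighted, and the weight on $u'$ is $O(\eta R)$. Since $M\lesssim R^{-2}$, the total is
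\beq
\int|YF|\,d\Gamma\lesssim R^{-3}\kappa\sqrt M+\eta R^{-2}M.
\label{grad}
\eeq

\step3 Consider the integral of $KF$ over the region where at least three variables have modulus at least $R/4$. If all six have modulus at least $R/8$, (\ref{E0}) gives $O(R^{-1}M^3)$. If not, we pair a small variable with a large one in (\ref{E1}) and get $O(R^{-3/2}M^{3/2})$. Both are $O(\eta R^{-2}M)$.

The rest of the support of $K$ on the resonant set lies in nine disjoint copies of the box
\[
x_1,y_1\in[R/2,6R],\qquad|x_2|,|x_3|,|y_2|,|y_3|<R/4.
\]
In this box $r\gtrsim R$, so $|\nabla K|\lesssim R^{-2}$. At $x=y=(x_1,0,0)$ one finds $K=b(x_1)/x_1$. Put $\rho=|x_2|+|x_3|+|y_2|+|y_3|$, so that $|x_1-y_1|\le\rho$ on the resonant set. Then
\[
K=h(x_1)h(y_1)+O(\rho R^{-2}),\qquad h(x)=\chi(x/R)/\sqrt x.
\]
The error contributes $O(R^{-3}M)$ by (\ref{E2}), where we pair $x_1$ with the small variable carrying the weight and $y_1$ with another small variable. The main term is a positive multiple of
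\beq
\iint|E_{hu}|^2\,|E_v|^4\,d\tau\,dz,\qquad v=u\,1_{|x|<R/4}.
\label{main}
\eeq

The bounds on $\|u\|$ and $\|u'\|$ give a point $|z_0|\le C$ with $|E_u(0,z_0)|\ge c$. The bound $\int_{|x|>L}|u|\,dx\lesssim L^{-1/2}$ gives $E_u$ a fixed modulus of continuity, and shows that $E_u-E_v=O(R^{-1/2})$. Hence $|E_v|\ge c/2$ on a square of fixed size centered at $(0,z_0)$. For bounded $z$, Plancherel's theorem in the variable $x^2$ gives
\begin{gather*}
\int|E_{hu}|^2d\tau=\pi\int\frac{|hu|^2}x\,dx\gtrsim\frac m{R^2},\\
\int\tau^2|E_{hu}|^2d\tau=\frac\pi4\int\Big|\del_x\frac{hu\,e^{izx}}x\Big|^2\frac{dx}x\lesssim\frac{\kappa^2+M}{R^4}.
\end{gather*}
Restricting (\ref{main}) to the square, we see that it is at least $cR^{-2}m-CR^{-4}(\kappa^2+M)$. We combine this with (\ref{exact}), (\ref{grad}) and $2\kappa\sqrt M/R\le\eta M+\kappa^2/(\eta R^2)$. The result is (\ref{force}).

\subsection{Lower bounds}

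We first relate $\kappa$ to the spectrum. For any $p\ge1$ and any $j$,
\beq
\kappa\le p\,M(\eta R/2,t)^{1/2}+C\,\|\xi\hat u\|_{L^2(|\xi|\ge p/2)}+C_j(\eta R)^{-j}.
\label{kappa}
\eeq
Indeed, $\kappa\le\|(\theta u)'\|$ for a smooth cutoff $\theta$ at scale $\eta R$ that equals 1 for $|x|\ge\eta R$ and 0 for $|x|\le\eta R/2$. The frequencies of $\theta u$ below $p$ give the first term. Those above $p$ come either from frequencies of $u$ above $p/2$, or from frequencies of $\theta$ above $p/2$. These give the other two terms.

We now prove (b). The definition of $\beta\ge1$ gives $M(R,0)\le R^{-2\beta+o(1)}$. It also gives a sequence $R\to\infty$ along which
\beq
m(0)\ge R^{-2\beta-o(1)},
\label{good}
\eeq
where for each $R$ we reflect $x\mapsto-x$ if necessary. Fix $\eps>0$ with $6s\eps<s-\beta$. Take $\eta=R^{-\eps/(2\beta+1)}$ and consider times $0\le t\le R^{3-4\eps}$.

By (\ref{persist}), $M\le R^{-2\beta+o(1)}$ and $M(\eta R/2,t)\le(\eta R)^{-2\beta+o(1)}$. By (\ref{massflux}), $m(t)\ge m(0)/2$. For $p=R^{1-\eps}$, the Fourier version of (\ref{persist}) gives $\|\xi\hat u\|_{L^2(|\xi|\ge p/2)}\lesssim p^{1-s}\le pR^{-\beta}$. So (\ref{kappa}) yields
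\[
\frac{\kappa^2}{\eta R^2}\le R^{-2\beta-\eps+o(1)}.
\]
Both negative terms in (\ref{force}) are therefore negligible, and $\dot J\ge R^{-2-2\beta-o(1)}$.

Take $t=R^{3-4\eps-o(1)}$. Since $|J|\le\kappa\sqrt M$, we must have $\kappa\ge R^{1-\beta-4\eps-o(1)}$ at one of the times $0$ and $t$. At that time, use (\ref{kappa}) with $p=R^{1-6\eps}$. The first and last terms on its right are negligible, so
\[
\|u\|_{H^s}\gtrsim p^{s-1}\kappa\ge R^{s-\beta-6s\eps}.
\]
The right side tends to infinity, so for large $R$ the time in question is $t$. Letting $\eps\to0$ proves (\ref{lower}).

Suppose now that $M(R,0)=R^{-2\beta+o(1)}$. Splitting the tail beyond $2R_0$ into dyadic shells shows that, for every large $R_0$, (\ref{good}) holds for some $R\in[R_0,R_0^{1+o(1)}]$. The argument then applies to every large $t$, with $R_0^{3-4\eps}=t$. This completes (b).

For (c), we use a category argument of the kind found in \cite{Hani,GG}. For each integer $j\ge1$, the data such that $\|u(t)\|_{H^s}>t^{(s-1)/3-1/j}$ for some $t>j$ form an open set. By (b), it contains every sum of a Schwartz function and a nonzero multiple of the function in (\ref{example}), so it is dense. The intersection of these sets, together with (a), gives (c).

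We shall also need a finite-time statement for Schwartz data. Let
\beq
u(0,x)=e^{-x^2}+R^{-3/2}\chi(x/R).
\label{schwartz}
\eeq
Then $\|xu(0)\|$ and all norms $\|u(0)\|_{H^s}$ are bounded uniformly in $R$. By (\ref{massflux}), $m\ge cR^{-2}$ for $t\le c_1R^3$, while $M\le CR^{-2}$. For a small fixed $\eta$, (\ref{force}) gives $R^4\dot J\ge c-C\kappa^2$, and we also have $R|J|\le C\kappa$. So $\kappa$ exceeds a positive constant at some time $T\le c_1R^3$. Taking $p$ to be a small multiple of $R$ in (\ref{kappa}), we conclude that
\beq
\int_{|\xi|\ge cR}\xi^2|\hat u(T,\xi)|^2d\xi\ge c,
\label{fraction}
\eeq
with $c>0$ independent of $R$. A fixed fraction of the kinetic energy thus reaches arbitrarily high frequencies.


\section{The quintic conformal flow}\label{sec:cf}

The resonant system of (\ref{NLW}) is derived in \cite{BBE}, where it is shown to satisfy $\FF_{L_+}=0$ with $G=1$. After a rescaling of time,
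\[
\HH(u_1,\dots,u_6)=\frac1{4\pi}\int_0^{2\pi}\!\!\int_{-1}^1\overline{U_1U_2U_3}\,U_4U_5U_6\,dx\,d\tau,\qquad U_j=\sum_nu_{j,n}P_n(x)e^{-in\tau},
\]
where $P_n$ are the Legendre polynomials. In particular $\NN(e_0)=e_0$ and $\Omega_n=3/(2n+1)$.

The Strichartz estimate on $S^2$ \cite{Kap,MSS} gives $\|U\|_{L^6}\lesssim\|u\|$, so $\HH$ is bounded on $\ell^2$. An output in mode $n$ requires an input in a mode at least $n/3$. A dyadic decomposition therefore gives, for the polarized nonlinearity,
\beq
\|\NN(u_1,\dots,u_5)\|_\sigma\lesssim\sum_j\|u_j\|_\sigma\prod_{i\ne j}\|u_i\|,\qquad\sigma>0.
\label{tame}
\eeq
Smooth data thus have global smooth solutions. We claim the following.

\begin{theorem}\label{thm:cf}
Fix $0<a<1/2$. For each large $\ell$ there is a time $T\lesssim\ell^2$ such that, for every $\Lambda\ge\sqrt\ell$, the quintic conformal flow has a smooth solution with
\[
\|\alpha(0)\|_\sigma\le C_\sigma\Lambda^{\sigma/2}\quad\mbox{for all }\sigma\ge0,\qquad\sum_{n\ge c\ell\Lambda}|\alpha_n(T)|^2\ge c\,\ell^{-1-2a}.
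\]
The constants are independent of $\ell$ and $\Lambda$.
\end{theorem}

\noindent The norm $\|\alpha\|_\sigma$ thus grows by a factor $\gtrsim\ell^{(\sigma-1)/2-a}$. For any $\sigma>1$, this is unbounded when $a$ is small.

We take $\alpha=B_\Lambda u$, where
\[
u(0)=e_0+\sqrt m\,w^\ell,\qquad m=\varrho^2/\ell,\qquad\varrho=\ell^{-a}.
\]
The packet is now too large for the linearization of section \ref{sec:gen}, so we follow one quadratic quantity instead. Step 1 describes the solution using conservation laws, and step 2 estimates the interactions. Step 3 shows that the packet turns, and step 4 applies the boost.

\step1 Conservation of mass and energy gives $\sum n|u_n|^2\le2\varrho^2$ and $|u_0|^2=1+O(\varrho^2)$. Write
\[
u=g+w,\qquad g_n=u_0p^n,\qquad p=u_1/u_0=O(\varrho),
\]
so that $w_0=w_1=0$ and $\|w\|_1\lesssim\varrho$. The sequence $g$ is one of the stationary states of \cite{BBE}. By (\ref{moebius}), it is a multiple of $e^{i\theta\hat n}B_{\Lambda'}e_0$ for some $\theta$ and $\Lambda'$. Hence $\NN(g)=\|g\|^4g$.

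As in the stability analysis of \cite{BHP}, we use the conserved quantity $D(u)=\|u\|^6-\HH(u,\dots,u)$. It vanishes at $g$ together with its gradient. Comparing its Hessian at $g$ with that at $e^{i\arg u_0}e_0$, we get
\[
D(u)=3\sum_{n\ge2}(1-\Omega_n)|w_n|^2+O(\varrho\|w\|^2).
\]
Since $1-\Omega_n\ge2/5$ for $n\ge2$, it follows that $\|w\|^2\lesssim m$ for all time.

Next, $\|\NN(g+w)-\NN(g)\|_1\lesssim\sqrt m$. For terms with at least two factors $w$ this follows from (\ref{tame}). For terms with one factor $w$ it follows by duality, since $\|U\|_{L^2}\lesssim\|u\|_{-1}$ and the wave associated with $g$ is bounded. The equations for $u_0$ and $u_1$, with $\|g\|^4=1+O(\sqrt m)$, give $\dot u_0=-iu_0+O(\sqrt m)$ and $\dot p=O(\sqrt m)$. Altogether,
\beq
\|w\|+\|\dot w\|_1\lesssim\sqrt m,\qquad|g_n|\lesssim2^{-n},\qquad|\dot g_n+ig_n|\lesssim\sqrt m\,2^{-n}.
\label{apriori}
\eeq

\step2 Let $A=L_+\Phi(\hat n/\ell)$, with $\Phi$ in a bounded subset of $C_c^\infty(1/2,2)$. Call a sequence \emph{regular} if it is $O(2^{-n})$. Suppose that all but $j$ arguments of $\FF_A$ are regular, and that the other $j$ have norm $\|\cdot\|\le1$. With $\lambda$ denoting a fixed power of $\ln\ell$, we claim the bounds
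\beq
\begin{array}{c|ccccc}
j&0,\,1&2&3,\,4&5&6\\ \hline
|\FF_A|\lesssim\rule{0mm}{5mm}&\ell^{-10}&\lambda\ell^{-1}&\lambda&\lambda\ell^{1/2}&\ell
\end{array}
\label{table}
\eeq
For $j=3$, the bound improves to $\lambda\ell^{-1/2}$ if one of the three arguments has $\|\cdot\|_1\le1$.

Consider first unit vectors supported in dyadic blocks $1+n\sim N$. Such a vector has $\|U\|_{L^\infty}\lesssim N^{1/2}$. For two blocks $N'\le N$, we use the classical bound $|P_n(\cos\vartheta)|^2\lesssim(1+n\sin\vartheta)^{-1}$ \cite{Szego}. Parseval's identity in $\tau$ for $U$, and the Cauchy--Schwarz inequality for $U'$, give
\beq
\|UU'\|_{L^2}^2\lesssim\int_0^\pi\frac1{N\sin\vartheta}\,\frac{N'}{1+N'\sin\vartheta}\,\sin\vartheta\,d\vartheta\lesssim\frac{\ln2N}N.
\label{bil}
\eeq
Order the six blocks as $N_1\ge\dots\ge N_6$. Then $\FF_A$ vanishes unless $N_2\sim N_1\gtrsim\ell$. Using (\ref{bil}) once or twice, with $L^6$ and $L^\infty$ bounds for the other factors, we find
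\[
|\HH|\lesssim\mathsf h\equiv\min\Big\{\Big(\frac{N_6\ln N_1}{N_1}\Big)^{1/2},\ \frac{(N_5N_6)^{1/2}\ln N_1}{N_1}\Big\}.
\]
We show that
\beq
|\FF_A|\lesssim\min(N_3,\ell)\,\mathsf h.
\label{dyadic}
\eeq
This is clear if $N_3\gtrsim\ell$, since $\|A\|\lesssim\ell$. If $N_3\ll\ell$, then $A$ acts only on the two highest arguments, which lie on opposite sides. So $\FF_A$ is a matrix element of $[S,A]$, where $S$ is the operator obtained by fixing the other four arguments of $\HH$. Now
\[
[S,A]=[S,L_+]\,\Phi(\hat n/\ell)+L_+[S,\Phi(\hat n/\ell)].
\]
Since $\FF_{L_+}=\FF_{\hat n}=0$, each of $[S,L_+]$ and $[S,\hat n]$ is a sum of four operators like $S$, with $L_\pm$ or $\hat n$ applied to one low argument. This costs $O(N_3)$. For the second term, write $\Phi$ as a Fourier integral and use
\[
[S,e^{i\theta\hat n/\ell}]=\frac i\ell\int_0^\theta e^{i\theta'\hat n/\ell}\,[S,\hat n]\,e^{i(\theta-\theta')\hat n/\ell}\,d\theta'.
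\]
The factor $1/\ell$ compensates $L_+$, which proves (\ref{dyadic}).

We now sum over the blocks. Powers of the frequency of a regular argument are harmless. For $j\le1$, one of the two highest arguments is regular, so the sum decays faster than any power of $\ell$. Otherwise, the largest regular frequency bounds $N_3$ if $j=2$, bounds $N_5$ if $j\le4$, and bounds $N_6$ if $j=5$. The sums over $N_1$ converge geometrically, and the others cost only logarithms. For $j=6$ we use $\|A\|\lesssim\ell$. This proves (\ref{table}).

For the improvement at $j=3$, note that $N_3$ is at most the largest frequency among the three regular arguments and the distinguished one. It then suffices to use $\min(N_3,\ell)\le(\ell N_3)^{1/2}$.

\step3 Put $\nu_n=\Omega_n-\Omega_{n+1}=6/[(2n+1)(2n+3)]$ and $T=\pi/\nu_\ell$. Fix $0\le\Phi_0\in C_c^\infty(1/2,2)$ equal to 1 near 1, and set
\[
A(t)=L_+\Phi_0(\hat n/\ell)\,e^{i(t-T)\nu},\qquad\zeta(t)=\langle u(t),A(t)u(t)\rangle.
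\]
For $0\le t\le T$, both $A$ and $\ell^2\dot A$ are of the type considered in step 2. We have
\beq
\dot\zeta=i\langle u,A\nu u\rangle+\tfrac i3\FF_A(g+w,\dots,g+w).
\label{zetadot}
\eeq
Expand the last term according to the number $j$ of factors $w$. By (\ref{apriori}) and (\ref{table}), the terms with $j=0,1,4,5,6$ are $O(\lambda\varrho m/\ell)$.

For $j=2$, we may replace $g$ by $e^{i\arg u_0}e_0$ with an error of the same size. What remains is $i\langle w,[\Omega,A]w\rangle=-i\langle w,A\nu w\rangle$. It cancels the first term of (\ref{zetadot}), up to an error exponentially small in $\ell$.

A term $F$ with $j=3$ is $O(\lambda m^{3/2})$, which is too large to integrate directly. But it oscillates. Let $q$ be the number of conjugated factors $g$ in $F$ minus the number of unconjugated ones, which is odd. By (\ref{apriori}) and the improved bound of step 2,
\[
\dot F=iqF+O(\lambda m^2+\lambda\ell^{-1/2}m^{3/2})=iqF+O(\lambda\varrho m/\ell).
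\]
Hence $\int_0^TF\,dt=O(\lambda m^{3/2}+\lambda\varrho m\ell)$.

Since $T\lesssim\ell^2$ and $\lambda\varrho\to0$, we conclude that $\zeta(T)-\zeta(0)=o(m\ell)$. On the support of $w^\ell$ we have $T\nu_n=\pi+o(1)$. Therefore
\beq
\langle u(T),L_+\Phi_0(\hat n/\ell)\,u(T)\rangle=-m\ell\,(1+o(1)).
\label{turned}
\eeq

\step4 At time $T$, let $v=u-u_0e_0$ and $y=\Phi_0(\hat n/\ell)u$. Energy conservation gives $\|y\|^2\lesssim m$ and $\langle v,L_\Lambda v\rangle\lesssim\Lambda m\ell$. The commutator $[L_+,\Phi_0(\hat n/\ell)]$ is bounded and involves only modes $n\sim\ell$. So $\mathrm{Re}\langle v,Xy\rangle$ differs from the real part of (\ref{turned}) by $O(m)$. Since $\langle v,L_0y\rangle\ge0$, (\ref{LL}) gives
\[
\mathrm{Re}\langle v,L_\Lambda y\rangle\ge\Lambda m\ell/4.
\]
Let $\Pi$ be the spectral projection of $L_\Lambda$ on $[c_0\Lambda\ell,\infty)$. Then
\[
|\langle v,L_\Lambda y\rangle|\le\|\Pi v\|\,\|L_\Lambda y\|+(c_0\Lambda\ell)^{1/2}\|L_\Lambda^{1/2}v\|\,\|y\|\le C\Lambda\ell\big(\sqrt m\,\|\Pi v\|+\sqrt{c_0}\,m\big).
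\]
For small $c_0$, this forces $\|\Pi v\|\gtrsim\sqrt m$. By (\ref{packet}), $\|\Pi e_0\|$ decays faster than any power of $\ell$, so $\|\Pi u(T)\|^2\gtrsim m=\ell^{-1-2a}$. This is the lower bound claimed for $\alpha=B_\Lambda u$. The bound on $\alpha(0)$ is (\ref{packet}), and Theorem \ref{thm:cf} is proved.


\section{Growth of Sobolev norms in the quintic PDEs}

We now return to the original equations. Both are defocusing and energy-subcritical, and the data below give global smooth solutions.

\begin{theorem}\label{thm:pde}
Let $s>1$ and $\delta>0$.
\begin{itemize}
\item[(a)] Equation (\ref{NLS}) has a solution with Schwartz initial data such that
\[
\|\Psi(0)\|_{H^s}+\||x|^s\Psi(0)\|_{L^2}\le\delta,\qquad\sup_{t>0}\|\Psi(t)\|_{H^s}\ge1/\delta.
\]
\item[(b)] Equation (\ref{NLW}) has a smooth real axisymmetric solution such that
\[
\|(\phi,\del_t\phi)(0)\|_{H^s\times H^{s-1}}\le\delta,\qquad\sup_{t>0}\|(\phi,\del_t\phi)(t)\|_{H^s\times H^{s-1}}\ge1/\delta.
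\]
\end{itemize}
\end{theorem}

\noindent Energy conservation shows that neither statement holds at $s=1$.

\subsection{The resonant approximation in the critical norm}

We need the resonant approximation to be uniform under dilations and boosts, so we derive it in the invariant norm $\|\cdot\|$. With $\omega_n=n+1/2$, write $\Psi=\eps\sum a_ne^{-i\omega_nt}\psi_n$ for (\ref{NLS}). For (\ref{NLW}), write
\[
\phi=2\eps\,\mathrm{Re}\sum a_ne^{-i\omega_nt}P_n,\qquad\del_t\phi=2\eps\,\mathrm{Im}\sum\omega_na_ne^{-i\omega_nt}P_n.
\]
The norm of $(\phi,\del_t\phi)$ in $H^s\times H^{s-1}$ is then comparable to $\eps\|a\|_{2s-1}$.

Both linear equations satisfy Strichartz estimates on $[0,2\pi]$, see \cite{Carles} for the trap and \cite{Kap,MSS} for the sphere. These bound the spacetime $L^6$ norm of a solution, and its critical norm at each time, by the critical norm of the data plus the $L^{6/5}$ norm of the source. The critical space is $L^2$ for (\ref{NLS}) and $H^{1/2}\times H^{-1/2}$ for (\ref{NLW}).

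For bounded $\|a(0)\|$ and small $\eps$, the nonlinear solution therefore differs from the linear one by $O(\eps^5)$ in $L^6$ over one period. Inserting this in Duhamel's formula gives
\beq
a(2\pi)=a(0)-ic_*\eps^4\NN(a(0))+O(\eps^8)\qquad\mbox{in }\ell^2,
\label{euler}
\eeq
with a constant $c_*>0$. For the wave equation we use here the selection rule of \cite{BBE}: the only resonant terms with nonzero coupling are those with two conjugated and three unconjugated amplitudes.

The equation for $a$ is $2\pi$-periodic, and $\NN$ is Lipschitz on bounded sets of $\ell^2$. So (\ref{euler}) is an Euler scheme for (\ref{res}). Let $\alpha$ be the resonant solution with $\alpha(0)=a(0)$. For $j=\lfloor T/(c_*\eps^4)\rfloor$, the discrete Gronwall inequality gives
\beq
\|a(2\pi j)-\alpha(T)\|\le C\eps^4.
\label{approx}
\eeq
Both $C$ and the required smallness of $\eps$ depend only on $T$ and a bound for $\|a(0)\|$.

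\subsection{The Schr\"odinger equation in a trap}

Let $u$ be the resonant solution with data (\ref{schwartz}), and let $T$ be the time in (\ref{fraction}). Then $\|u(T)\|_{\dot H^s}\gtrsim R^{s-1}$. Put $D_\Lambda f(x)=\Lambda^{1/2}f(\Lambda x)$ and take
\[
\Psi(0)=\eps D_\Lambda u(0),\qquad\eps=c\,\delta\Lambda^{-s}.
\]
If $c$ is small, independently of $R$, the initial bound in (a) holds for all large $\Lambda$.

Keep $R$ fixed and let $\Lambda\to\infty$. Since $D_\Lambda u$ is a resonant solution, (\ref{approx}) shows that $D_\Lambda^{-1}a(2\pi j)\to u(T)$ in $L^2$. By lower semicontinuity of the norm,
\[
\liminf_{\Lambda\to\infty}\|\Psi(2\pi j)\|_{\dot H^s}\ge c\,\delta\,\|u(T)\|_{\dot H^s}\gtrsim\delta R^{s-1}.
\]
Choosing first $R$ and then $\Lambda$ large proves (a).

\subsection{The wave equation on the two-sphere}

Let $\sigma=2s-1$. Take the solution $\alpha$ of Theorem \ref{thm:cf}, with its parameter $a$ less than $(s-1)/2$. Use $\alpha(0)$ as the initial amplitudes, with $\eps=c\,\delta\Lambda^{-\sigma/2}$. The initial bound in (b) holds for small $c$.

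For fixed $\ell$, the time $T$ and the norm $\|\alpha(0)\|$ do not depend on $\Lambda$. The error in (\ref{approx}) thus tends to zero as $\Lambda\to\infty$. For large $\Lambda$, the amplitudes of the PDE inherit the lower bound of Theorem \ref{thm:cf}, and
\[
\|(\phi,\del_t\phi)(2\pi j)\|_{H^s\times H^{s-1}}\gtrsim\eps\,(\ell\Lambda)^{\sigma/2}\,\ell^{-1/2-(s-1)/2}\gtrsim\delta\,\ell^{(s-1)/2}.
\]
Choosing $\ell$ large proves (b).


\section{Outlook}

The extra conservation law of \cite{AO,BBE} is responsible for the explicit regular solutions of these systems. We have seen that its symmetry also turns the dephasing of a small wave packet into arbitrarily large growth of Sobolev norms. For the two quintic PDEs, this growth occurs at every regularity above the energy. For the Schr\"odinger resonant system, an algebraic tail supplies such packets at all scales, and the cascade continues forever. In particular, by Theorem \ref{thm:cascade}, a solution of finite variance that is bounded in every $H^s(\R)$ must be a Schwartz function.

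Two questions remain open here. The first is whether a single smooth solution of (\ref{NLS}) or (\ref{NLW}) can be unbounded. The second concerns Schwartz solutions of the Schr\"odinger resonant system. The solutions in Theorem \ref{thm:cascade}(b) belong to $H^s(\R)$ at all times, but their oscillator norms $\|\alpha\|_s$ are infinite. The theorem therefore does not decide whether those norms can be finite and unbounded. Either question seems to require a way of renewing the tail, which we have placed in the initial data.


\section*{Appendix: Further systems with large norm growth}

The following systems satisfy $\FF_{L_+}=0$ by \cite{AO,BBE}. We check the other hypotheses of Theorem \ref{thm:gen}.

\begin{itemize}
\item The maximally rotating systems of \cite{CEL} and their quintic versions in \cite{BBE} have, up to normalization,
\[
C_{n_1\dots n_km_1\dots m_k}=\frac{N!}{(kG)_N}\prod_{j=1}^kf_{n_j}f_{m_j},\qquad N=n_1+\dots+n_k.
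\]
The sum of $\prod f_{n_j}^2$ at fixed $N$ equals $(kG)_N/N!$, so $|C|\le1$. Also $\Omega_n=k(G)_n/(kG)_n$, and $\Omega_n-\Omega_{n+1}$ is of order $n^{-(k-1)G-1}$. Any $\gamma>(k-1)G+1$ is allowed.

\item For $k=2,3$ and $G=2$, consider
\[
C_{n_1\dots n_{2k}}=\int_0^\pi\frac{dx}{\sin^2x}\prod_{j=1}^{2k}\frac{\sin(n_j+1)x}{\sqrt{n_j+1}}.
\]
Up to normalization, these are the cubic conformal flow \cite{CF} and the trigonometric quintic system of \cite{BBE}. Since $\int_0^\pi\sin^2nx/\sin^2x\,dx=\pi n$, the Cauchy--Schwarz inequality gives $|C|\le\pi$. For $n\ge1$, $\Omega_n$ is a positive constant divided by $n+1$. Any $\gamma>2$ is allowed.
\end{itemize}

\end{document}
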